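# The full autoequivalence group of an open degenerate K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the toric boundary of $\operatorname{Tot}(K_{\mathbb P^2})$, an open piece of a type III degeneration of K3 surfaces. Arai computed the group of autoequivalences of $D^b(X)$ that preserve one component of a space of stability conditions, and conjectured that this space is connected. We prove the conjecture, so that the whole group $\operatorname{Aut}D^b(X)$ is $\mathbb Z\times\Gamma_1(3)\times\operatorname{Aut}(X)$. We also determine all autoequivalences when the coordinate triangle is replaced by any plane curve of degree divisible by three. For an arbitrary semiprojective toric Calabi–Yau threefold, we show that every autoequivalence and every stability condition of the boundary comes from the threefold.

## 1. Introduction

### 1.1. Background and motivation

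Bayer and Macrì [BM] described the component of the stability manifold of $\mathfrak X=\operatorname{Tot}(K_{\mathbb P^2})$ that contains the geometric stability conditions, together with its symmetry group. Arai [Ar] carried this description over to the reducible surface $X=\{x_1x_2x_3=0\}\subset\mathfrak X$, with half-spherical twists in place of spherical twists.

Write $\mathcal D=D^b(X)$, and let $\mathcal D_0$ be the subcategory supported on $\mathbb P^2$. Arai proved that the autoequivalences preserving the geometric component $\operatorname{Stab}^\dagger(\mathcal D_0)$ form the group
$$\operatorname{Aut}^\dagger(\mathcal D)\cong\mathbb Z\times\Gamma_1(3)\times\operatorname{Aut}(X).$$
Wall-crossing inside one component cannot detect autoequivalences that move that component. Accordingly, the connectedness of $\operatorname{Stab}(\mathcal D_0)$ and the equality $\operatorname{Aut}^\dagger(\mathcal D)=\operatorname{Aut}(\mathcal D)$ were left as [Ar, Conjecture 1.4]. Connectedness is not a formal property: it fails for some Calabi–Yau threefolds [No].

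### 1.2. Results

A nonzero form $t\in\mathbb C[x_1,x_2,x_3]$ of degree $3m>0$ is a regular function on $\operatorname{Tot}(K_{\mathbb P^2})$. Let $X$ be its zero scheme, which need not be reduced. Arai's surface is the case $t=x_1x_2x_3$.

**Theorem 1.1** (Section 6.3). *For every such $t$, the space $\operatorname{Stab}(\mathcal D_0)$ is connected and simply connected.*

The half-spherical twist along $\mathcal O_{\mathbb P^2}$ and the functor $-\otimes\mathcal O_X(1)$ generate a copy of $\Gamma_1(3)$. Put $\operatorname{Pic}^0(X)=\ker(\operatorname{Pic}X\to\operatorname{Pic}\mathbb P^2)$.

**Theorem 1.2** (Section 5.3). *For every such $t$, each autoequivalence of $D^b(X)$ can be written uniquely as*
$$[n]\circ\gamma\circ f_*\circ(-\otimes\mathcal L),\qquad n\in\mathbb Z,\ \gamma\in\Gamma_1(3),\ f\in\operatorname{Aut}(X),\ \mathcal L\in\operatorname{Pic}^0(X).$$
*For $t=x_1x_2x_3$ we have*
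$$\operatorname{Aut}D^b(X)\cong\mathbb Z\times\Gamma_1(3)\times\bigl(S_3\ltimes(\mathbb C^*)^3\bigr).$$

The passage from the singular surface to the threefold works with any number of compact components. Let $\Delta$ be a convex lattice polygon, and let $\operatorname{Spec}R$ be the toric threefold of the cone over $\Delta$. Let $\mathfrak X$ be a projective crepant resolution of $\operatorname{Spec}R$, with toric boundary $X$. Denote by $\mathcal D_0\subset D^b(X)$ and $\widetilde{\mathcal D}_0\subset D^b(\mathfrak X)$ the subcategories supported over the torus-fixed point of $\operatorname{Spec}R$. Let $B(\mathfrak X)$ be the group of graded $R$-linear autoequivalences of $D^b(\mathfrak X)$, defined in Section 3.

**Theorem 1.3** (Theorems 4.4 and 6.1). *For every $\Delta$ and $\mathfrak X$ there is an exact sequence*
$$1\to B(\mathfrak X)\to\operatorname{Aut}D^b(X)\to\operatorname{Aut}(\Delta)\ltimes(\mathbb C^*)^3\to1,$$
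*where $\operatorname{Aut}(\Delta)$ is the group of affine lattice symmetries of $\Delta$. Moreover, $\operatorname{Stab}(\widetilde{\mathcal D}_0)\cong\operatorname{Stab}(\mathcal D_0)$.*

The last isomorphism concerns the entire stability manifolds. The comparison in [Ar, Theorem 5.4] treats only those components that come from $\mathfrak X$.

### 1.3. Relation to K3 surfaces and to earlier work

We lift autoequivalences to $\mathfrak X$ by combining three tools: Rickard's lifting of tilting complexes [Ri], the gradability argument of Keller, Murfet and Van den Bergh [KMV], and the moduli construction of [BKR, VdB].

For $\mathbb P^2$, we then let the lifts act on a smooth K3 surface of degree two through Orlov's equivalence [Or]. There the theorem of Bayer and Bridgeland [BB] applies. Nordskova and Van den Bergh [NV] earlier used [BB] to study exceptional collections on Fano threefolds. Lemma 5.2 ensures that our passage to the K3 surface loses no information.

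For connectedness we use Langton's modifications, as adapted to derived categories in [AP], to construct stable objects in the class of a point. The strategy of turning such objects into an autoequivalence is also the one used by Ouchi [Ou] for K3 surfaces.

### 1.4. Future directions

We compute $B(\mathfrak X)$ explicitly only for $\operatorname{Tot}(K_{\mathbb P^2})$. For other polygons, Theorem 1.3 reduces both the autoequivalence problem and the connectedness problem to the smooth threefold, but does not solve them.

### 1.5. Organization of the paper

Sections 2 and 3 collect background and fix the setting. Section 4 lifts autoequivalences to the total space. Section 5 computes the group for $\mathbb P^2$, and Section 6 treats stability conditions.

### 1.6. Notations and conventions

We work over $\mathbb C$, and functors are derived. Equivalences are of Fourier–Mukai type, that is, they lift to dg enhancements. For Arai's surface this is no restriction, by [Ar, Proposition 6.7]. Stability conditions satisfy the support property.

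We use two standard facts. First, a complex supported at a closed point, with scalar endomorphisms and no negative self-extensions, is a shifted skyscraper sheaf [Hu, Lemma 4.5]. Second, an equivalence between connected smooth quasi-projective varieties that takes skyscraper sheaves to shifted skyscraper sheaves is *standard*, that is, of the form $f_*(-\otimes\mathcal L)[n]$ [Ar, Lemma A.2].

## 2. Preliminaries

### 2.1. Masses

The mass $m(E)$ is the sum of $|Z(A)|$ over the Harder–Narasimhan (HN) factors $A$ of $E$. It is subadditive in exact triangles [Ik, Proposition 3.3]. By the support property, semistable objects of bounded mass have only finitely many classes.

### 2.2. Moduli spaces of modules

Let $R$ be a three-dimensional normal Gorenstein domain of finite type. Let $\Lambda=\operatorname{End}_R(\bigoplus_jM_j)$ be a noncommutative crepant resolution (NCCR) with $\operatorname{rk}M_0=1$. Put $r=(\operatorname{rk}M_j)_j$. A weight $\vartheta$ with $\vartheta(r)=0$ is *generic* if it does not vanish on any smaller nonzero dimension vector.

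**Theorem 2.1** ([VdB, Theorem 6.3.1], [BKR, §8]). *For generic $\vartheta$, the fine moduli space $M_\vartheta(\Lambda)$ of stable modules of dimension vector $r$ is a projective crepant resolution of $\operatorname{Spec}R$. Its universal module induces an equivalence $D^b(M_\vartheta(\Lambda))\cong D^b(\Lambda)$.*

We also use the fact that the endomorphism algebra of a tilting complex over an NCCR is again an NCCR [IW, §4].

### 2.3. K3 surfaces of degree two

Let $S\to\mathbb P^2$ be a K3 double plane of Picard rank one. Its only nontrivial automorphism is the covering involution $\iota$. The following consequence of [BB] is known, and we include the deduction.

**Lemma 2.2.** *For every $\Theta\in\operatorname{Aut}D^b(S)$ there is $g\in\langle[1],T_{\mathcal O_S},-\otimes\mathcal O_S(1)\rangle$ such that $g\Theta(\mathcal O_p)$ is $\mathcal O_p$ or $\mathcal O_{\iota p}$ for every $p\in S$.*

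*Proof.* For $z$ in the upper half-plane $\mathbb H$, put $Z_z(r,d,s)=2dz-s-rz^2$. By [Br, Theorem 1.1], the quotient $\operatorname{Stab}^\dagger(S)/\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$ covers the complement in $\mathbb H$ of the points $(d+\sqrt{-1})/r$ with $rs-d^2=1$. These points form the $\mathrm{PSL}_2(\mathbb Z)$-orbit of $\sqrt{-1}$. The geometric chamber maps isomorphically onto the complement of the vertical segments below them.

Autoequivalences act on $\mathbb H$ through $\mathrm{PSL}_2(\mathbb Z)$. The functor $-\otimes\mathcal O_S(1)$ acts by a unit translation, and $T_{\mathcal O_S}$ acts by $z\mapsto-1/z$.

Lift the usual fundamental domain, with $\sqrt{-1}$ removed, to a subset $\mathcal F$ of the geometric chamber. Its vertical sides are shared with its translates by $\mathcal O_S(\pm1)$.

Below each of its two circular sides lies a triangle in the closure of the geometric chamber, having the segment $(0,\sqrt{-1})$ as a side. At a general point of that side, either all $T_{\mathcal O_S}(\mathcal O_p)$ or all $T^{-1}_{\mathcal O_S}(\mathcal O_p)$ are stable [Br, Theorem 12.1]. The triangle is therefore one half of $T^{\pm1}_{\mathcal O_S}(\mathcal F)$. Thus every side of $\mathcal F$ is shared with a translate. By path lifting, the translates cover the whole quotient.

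By [BB, Theorem 1.3], $\Theta$ preserves $\operatorname{Stab}^\dagger(S)$. Hence some $g\Theta$ maps an interior point of $\mathcal F$ into $\mathcal F$. It then acts trivially on $\mathbb H$, and so by $\pm1$ on the numerical Grothendieck group. In the geometric chamber, the stable objects of class $\pm[\mathcal O_p]$ are shifted skyscraper sheaves. So $g\Theta$ is standard, and it remains to adjust $g$ by a shift. ∎

## 3. Setting

Let $R$ and $\Lambda$ be as in Section 2.2. Assume that $R=\bigoplus_{n\ge0}R_n$ is graded with $R_0=\mathbb C$, and that the $M_j$ are graded. Write $\mathfrak m=R_{>0}$, and let a hat denote $\mathfrak m$-adic completion.

Fix a generic $\vartheta$ and a nonzero homogeneous $t\in\mathfrak m$. Put
$$\mathfrak X=M_\vartheta(\Lambda),\qquad i\colon X=\{t=0\}\hookrightarrow\mathfrak X.$$
Then $X$ is the moduli space of stable $\Lambda/t$-modules. The tilting bundle $\mathcal T=\bigoplus_j\mathcal T_j$ dual to the universal module identifies
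$$D^b(\mathfrak X)=D^b(\Lambda),\qquad \mathcal D:=D^b(X)=D^b(\Lambda/t).$$
Let $Z_0$ be the reduced fiber over $\mathfrak m$. Let $\mathcal D_0\subset\mathcal D$ and $\widetilde{\mathcal D}_0\subset D^b(\mathfrak X)$ be the subcategories supported on $Z_0$.

A *graded equivalence* between two such resolutions is an equivalence with an $R$-linear, $\mathbb G_m$-equivariant dg lift. Concretely, it is given by a graded tilting complex together with an identification of its endomorphism algebra as a graded $R$-algebra. We write $B(\mathfrak X)\subset\operatorname{Aut}D^b(\mathfrak X)$ for the group of graded autoequivalences.

By tensoring the tilting complex, a graded equivalence $\Psi$ can be base changed to $R/t$ or to a finite flat graded $R$-algebra. Base change respects composition, push-forward and perfect complexes. We denote the base change to $R/t$ by $\Psi_X$.

**Example 3.1 (toric boundaries).** Let $R$ be the toric ring of a polygon $\Delta$, with an $\operatorname{Aut}(\Delta)$-invariant positive grading. Let $t$ be the monomial defining the boundary. A consistent dimer model for $\Delta$ gives a graded NCCR $\Lambda$ [Bro]. Every projective crepant resolution is $M_\vartheta(\Lambda)$ for some generic $\vartheta$ [IU].

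**Example 3.2 (the projective plane).** Let $A=\mathbb C[x_1,x_2,x_3]$ and $R_n=A_{3n}$. Take $\mathfrak X=\operatorname{Tot}(K_{\mathbb P^2})$ and $\mathcal T=\mathcal O\oplus\mathcal O(1)\oplus\mathcal O(2)$, and let $t$ be arbitrary. Here $Z_0=\mathbb P^2$, and $\mathfrak X$ is the only projective crepant resolution.

In both examples every autoequivalence of $\mathcal D$ preserves $\mathcal D_0$. Indeed, it induces an automorphism of $HH^0(X)=R/t$, compatibly with supports, and this automorphism must fix $\mathfrak m$. In Example 3.1, $\mathfrak m$ is the only point lying on all components of $\operatorname{Spec}R/t$. In Example 3.2, it is the only point whose supported category has Grothendieck group of rank greater than one.

## 4. Lifting autoequivalences to the total space

### 4.1. Tilting complexes

Let $e$ be the Euler derivation. A *connection* on a complex of modules is a $\mathbb C$-linear chain map $\nabla$ satisfying $\nabla(am)=e(a)m+a\nabla m$.

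A bounded complex $P$ of finitely generated projectives with $\operatorname{Ext}^1(P,P)=0$ has a connection. To see this, choose one on each term. The commutator with the differential is a chain map $P\to P[1]$, and a null-homotopy supplies the required correction.

**Proposition 4.1.** *Let $\widehat P=\bigoplus_j\widehat P_j$ be a tilting complex over $\widehat\Lambda$ with $|\operatorname{rk}\widehat P_j|=r_j$, where ranks are taken as complexes of sheaves.*

1. *The complex $\widehat P$ is, summand by summand, the completion of a graded tilting complex $P$.*
2. *Put $\Lambda'=\operatorname{End}(P)$ and $\mathfrak X'=M_\vartheta(\Lambda')$, and let $\Psi\colon D^b(\mathfrak X')\cong D^b(\Lambda')\cong D^b(\mathfrak X)$ be the resulting graded equivalence. An object $F\in\widetilde{\mathcal D}_0$ is of the form $\Psi(\mathcal O_{x'})$ if and only if $\operatorname{RHom}(P,F)$ is a $\vartheta$-stable module of dimension vector $r$.*

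*Proof.* For (1) we follow [KMV, §6]. Choose a connection on each $\widehat P_j$. It acts on the finite-dimensional quotients $\widehat P_j/\mathfrak m^n\widehat P_j$. The real parts of its eigenvalues on $\mathfrak m^n\widehat P_j/\mathfrak m^{n+1}\widehat P_j$ tend to infinity with $n$. Hence $\widehat P_j$ is the product of its generalized eigenspaces, and these are finite-dimensional.

Place the generalized eigenspace of $c$ in degree $\lfloor\operatorname{Re}c\rfloor$. The direct sum is a complex $P_j$ of finitely generated graded modules with completion $\widehat P_j$. Projectivity and the tilting property can be checked after completion, because everything is graded.

Statement (2) is Theorem 2.1 for the NCCR $\Lambda'$. ∎

**Theorem 4.2.** *Let $\Phi\in\operatorname{Aut}(\mathcal D)$ preserve $\mathcal D_0$. Then*
$$\Phi\cong\Psi_X\circ f_*\circ(-\otimes\mathcal L),$$
*where $\Psi\colon D^b(\mathfrak X')\to D^b(\mathfrak X)$ is a graded equivalence from a projective crepant resolution $\mathfrak X'$, the map $f$ is an isomorphism from $X$ to $X'=\{t=0\}\subset\mathfrak X'$, and $\mathcal L\in\operatorname{Pic}X$.*

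*Proof.* Put $Q_j=\Phi(\mathcal T_j|_X)$ and $Q=\bigoplus_jQ_j$. The resolution is an isomorphism over a dense open subset of $\operatorname{Spec}R/t$. So $\Phi$ takes some skyscraper sheaf to a shifted skyscraper sheaf. Since $X$ is connected, it follows that $|\operatorname{rk}Q_j|=r_j$.

*Step 1: construction of $\Psi$.* As in [Ri], lift the terms of $\widehat Q_j$ to projective $\widehat\Lambda$-modules, and lift the differential modulo successive powers of $t$. The obstructions lie in $\operatorname{Ext}^2(\widehat Q_j,\widehat Q_j)=0$. We obtain a perfect complex $\widehat P=\bigoplus_j\widehat P_j$ with $\widehat P/t\cong\widehat Q$. By Nakayama's lemma it generates and has no self-extensions in nonzero degrees. So it is tilting.

Let $P,\Lambda',\mathfrak X',\Psi$ be given by Proposition 4.1, and put $Q'=P/t$. Then $Q_j$ and $Q'_j$ have isomorphic completions.

*Step 2: $\Psi_X^{-1}\Phi$ is a Morita equivalence.* Both $Q$ and $Q'$ have connections. Hence so do the finitely generated $R$-modules $\operatorname{Ext}^k(Q,Q')$ and $\operatorname{Ext}^k(Q',Q)$. The annihilator of a module with a connection is stable under $e$, and is therefore homogeneous. For $k\ne0$ these modules vanish at $\mathfrak m$, so they vanish.

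Thus the tilting complexes $Q$ and $Q'$ define the same t-structure. In other words, $\Theta=\Psi_X^{-1}\Phi$ is induced by an equivalence $\operatorname{mod}\Lambda/t\to\operatorname{mod}\Lambda'/t$.

*Step 3: $\Theta$ preserves dimension vectors.* We must check that $\chi(Q_j,N)=\chi(Q'_j,N)$ for every finite-dimensional $\Lambda/t$-module $N$. The Rees construction for the filtration $\Lambda_{\le k}N$ degenerates $N$ to a graded module. Both Euler characteristics are constant in this family. They agree on the graded module, which is supported at $\mathfrak m$.

It follows that $\Theta$ identifies families of $\vartheta$-stable modules over the two algebras. It therefore induces an isomorphism $f\colon X\to X'$ of fine moduli schemes, and matches the universal modules up to a line bundle $\mathcal L$. This says precisely that $\Theta\cong f_*(-\otimes\mathcal L)$. ∎

### 4.2. Toric boundaries

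Consider Example 3.1. The group $N=\operatorname{Aut}(\Delta)\ltimes(\mathbb C^*)^3$ acts faithfully on $R$. It preserves the grading and the ideal $(t)$.

**Lemma 4.3.** *Let $\mathfrak X$ and $\mathfrak X'$ be projective crepant resolutions, with boundaries $X$ and $X'$.*

1. *The restriction $\operatorname{Pic}\mathfrak X\to\operatorname{Pic}X$ is bijective.*
2. *Every isomorphism $X\to X'$ extends uniquely to an isomorphism $\mathfrak X\to\mathfrak X'$ covering an element of $N$.*

*Proof.* (1) Cover $\mathfrak X$ by the charts $\mathbb A^3$ attached to the triangles of the triangulation of $\Delta$. These charts and their intersections $\{xyz=0\}$ with $X$ have trivial Picard groups. So both Picard groups are computed by Čech complexes of units.

If some triangles have a common point, then restriction to $X$ is bijective on the units of the intersection of their charts. Otherwise that intersection is the open torus, which misses $X$. Thus restriction of Čech complexes is surjective. Its kernel is the cochain complex, with constant coefficients, of a full simplex relative to the nerve of the cover of $\Delta$ by triangles. This nerve is contractible, so the kernel is acyclic.

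(2) Each component of $X$ is a toric surface whose boundary is its intersection with the other components. An isomorphism $X\to X'$ therefore induces an isomorphism of triangulations. It preserves the self-intersection numbers of the compact double curves. These numbers are the coefficients of the linear relations among the rays of adjacent cones. So the isomorphism of triangulations is induced by an element of $\operatorname{Aut}(\Delta)$.

After undoing that element, we have an automorphism acting on each component by a torus translation. On each chart $\{xyz=0\}$ it is the restriction of a unique element of $(\mathbb C^*)^3$. Two adjacent charts give the same element, since the torus acts faithfully on the union of their two common components. ∎

**Theorem 4.4.** *There is an exact sequence $1\to B(\mathfrak X)\to\operatorname{Aut}(\mathcal D)\to N\to1$.*

*Proof.* Let $\widetilde B\subset\operatorname{Aut}D^b(\mathfrak X)$ be the group of compositions $\Psi\circ g_*$, where $g\colon\mathfrak X\to\mathfrak X'$ covers an element of $N$ and $\Psi$ is a graded equivalence. The action on $HH^0(\mathfrak X)=R$ defines a homomorphism $\widetilde B\to N$ with kernel $B(\mathfrak X)$. It is onto, because all projective crepant resolutions are moduli spaces for the same graded algebra $\Lambda$.

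Restriction $\widetilde B\to\operatorname{Aut}(\mathcal D)$ is surjective by Theorem 4.2 and Lemma 4.3. An element of its kernel fixes $\mathcal O_x$ for all $x\in X$. It takes the remaining skyscraper sheaves, which lie on the open torus, to shifted skyscraper sheaves. It is therefore standard, and it is trivial by Lemma 4.3. ∎

## 5. Autoequivalence group

In this section we consider Example 3.2. Put $\alpha=T_{\mathcal O_{Z_0}}$ and $\beta=-\otimes\mathcal O(1)$. These graded autoequivalences generate $\Gamma_1(3)$, which acts faithfully on $K(\widetilde{\mathcal D}_0)$ [BM, §8]. By definition, $\alpha_X$ is the half-spherical twist.

### 5.1. An action on a K3 surface

The tilting bundle identifies $D^b_{\mathbb G_m}(\mathfrak X)$ with $D^b(\operatorname{gr}A)$. Under this identification:

- $\mathcal O(k)$ corresponds to $A(k)$ for $k=0,1,2$;
- the twist by the basic character of $\mathbb G_m$ corresponds to the shift of grading $(3)$;
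- $\mathcal O_{Z_0}$ corresponds to the simple module $\mathbb C$.

We have $\alpha(\mathbb C)=\mathbb C(3)[-2]$. The twist $\alpha$ fixes $\mathcal O(1)$ and $\mathcal O(2)$, and it takes the ideal sheaf of $Z_0$ to $\mathcal O$. Hence $\alpha\beta$ and $(1)$ agree on the summands of $\mathcal T$. They also agree on morphisms, as one sees away from $Z_0$. Therefore
$$\alpha\beta\cong(1).$$

Choose a very general sextic $h\in R_2$ and put
$$R^+=R[w]/(w^2-h),\qquad A^+=A\otimes_RR^+,\qquad \mathfrak X^+=\mathfrak X\times_R\operatorname{Spec}R^+.$$
Here $w$ has degree $1$ in $R^+$ and degree $3$ in $A^+$. Then $S=\operatorname{Proj}A^+$ is a K3 double plane of Picard rank one. Base change gives $D^b_{\mathbb G_m}(\mathfrak X^+)\cong D^b(\operatorname{gr}A^+)$.

The Gorenstein parameter of $A^+$ is zero. By Orlov's theorem [Or, Theorem 2.5], the functor
$$D^b(S)\to D^b(\operatorname{gr}A^+)/\operatorname{Perf},\qquad F\mapsto\bigoplus_{k\ge1}R\Gamma(S,F(k)),\tag{5.1}$$
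is an equivalence. Let $\Psi$ be a graded autoequivalence with a chosen equivariant lift. Its base change $\Psi^+$ induces an autoequivalence $\kappa(\Psi)$ of $D^b(S)$, and $\kappa$ respects composition.

For $p\in S$, let $\ell_p$ be the coordinate ring of the corresponding ray in $\operatorname{Spec}A^+$, and put $L_p=(\ell_p)_{\ge1}\cong\ell_p(-1)$. Under (5.1),
$$\mathcal O_p\mapsto L_p,\qquad \mathcal O_S\mapsto A^+_{\ge1}\cong\mathbb C[-1].$$
On $\mathfrak X^+$, the module $L_p$ is, up to a character, the structure sheaf of an affine line lying over the image of $p$ in $\mathbb P^2$.

The middle terms of the exact sequences
$$0\to\mathbb C(-3)\to\mathbb C\otimes_AA^+\to\mathbb C\to0,\qquad 0\to L_p(-3)\to L_p\otimes_AA^+\to L_{\iota p}\to0$$
are perfect. So in the quotient category we have
$$\mathbb C(3)\cong\mathbb C[1],\qquad L_p(-3)\cong L_{\iota p}[-1].\tag{5.2}$$

**Lemma 5.1.** *We have $\kappa(\alpha)\cong T_{\mathcal O_S}$ and $\kappa(\beta)\cong-\otimes\mathcal O_S(\pm1)$.*

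*Proof.* The functor $\beta^+$ fixes every $L_p$. Hence $\kappa(\beta)=-\otimes\mathcal O_S(m)$ for some $m$. Also $\alpha^+(L_p)=L_p(1)=\ell_p$.

The triangle $\mathbb C[-1]\to L_p\to\ell_p$ exhibits $\kappa(\alpha)(\mathcal O_p)$ as the cone of a map $\mathcal O_S\to\mathcal O_p$. This map is nonzero, because its cone is indecomposable. Moreover, $\kappa(\alpha)(\mathcal O_S)=\mathcal O_S[-1]$ by (5.2). Thus $T_{\mathcal O_S}^{-1}\kappa(\alpha)$ fixes $\mathcal O_S$ and all skyscraper sheaves, so it is the identity.

Since $A^+$ is a hypersurface of degree six, $\kappa(\alpha\beta)^6$ acts on objects as $[2]$. The Möbius transformation $z\mapsto-1/(z\pm m)$ therefore has finite order, which gives $|m|\le1$. Finally, $m\neq0$ because $T_{\mathcal O_S}^6(\mathcal O_S)=\mathcal O_S[-6]$. ∎

### 5.2. The K3 surface detects supports

We identify $Z_0$ with the reduced fiber of $\mathfrak X^+$ over the vertex.

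**Lemma 5.2.** *Let $\Psi\in B(\mathfrak X)$ and $x\in Z_0$. Then $\Psi^+(\mathcal O_x)$ is not perfect at any point of its support.*

*Proof.* Put $C=\operatorname{Sym}R_1$. Since $R$ is generated in degree one, $h$ is the image of a quadratic form $q\in C$. The ring $C^+=C[w]/(w^2-q)$ is singular at the origin. So its residue field there has infinite flat dimension.

On the other hand, $C$ is regular, $C^+$ is flat over $C$, and $\mathfrak X^+=\mathfrak X\times_C\operatorname{Spec}C^+$. Hence the local rings of $\mathfrak X^+$ have finite flat dimension over $C^+$. The same then holds for perfect complexes over these local rings.

Represent $\Psi^+$ by $\operatorname{Hom}^\bullet(P,-)$, where $P$ is a bounded complex of projective $\Lambda\otimes_RR^+$-modules. The sheaf $\mathcal O_x$ corresponds to a module $N$ killed by $R^+_{>0}$. A stalk of $\Psi^+(\mathcal O_x)$ is then computed by
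$$\operatorname{Hom}^\bullet(P,N)\otimes_{\operatorname{End}^\bullet(P)}K,$$
where $K$ is a K-flat dg module representing the stalk of the tilting bundle.

This complex is killed by $R^+_{>0}$. As a complex over $C^+$, it is thus a direct sum of shifts of the residue field. If it has finite flat dimension, it is zero. ∎

**Proposition 5.3.** *The group $B(\mathfrak X)$ is generated by $[1]$, $\alpha$ and $\beta$.*

*Proof.* Let $\Psi\in B(\mathfrak X)$. By Lemmas 2.2 and 5.1, we may assume that $\kappa(\Psi)$ takes each $\mathcal O_p$ to $\mathcal O_p$ or $\mathcal O_{\iota p}$.

Let $x\in Z_0$, and let $p\in S$ lie over it. With a suitable linearization, $\mathcal O_x$ is the cone of a map $L_p(-3)\to L_p$. By (5.2), the object $\Psi^+(\mathcal O_x)$ lies in the thick subcategory generated by $L_p$, $L_{\iota p}$ and the perfect complexes. It is therefore perfect at every point of $Z_0\setminus\{x\}$.

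By $R$-linearity it is supported on $Z_0$. Lemma 5.2 shows that it is supported at $x$. Hence $\Psi(\mathcal O_x)$ is a shift of $\mathcal O_x$. The same holds for $x\notin Z_0$, again by $R$-linearity. Thus $\Psi$ is a shift of a power of $\beta$. ∎

### 5.3. Proof of Theorem 1.2

Apply Theorem 4.2. The resolution $\mathfrak X'$ is isomorphic to $\mathfrak X$ over $R$, so $\Psi\in B(\mathfrak X)$. Proposition 5.3 then gives the required expression, once a power of $\mathcal O_X(1)$ is absorbed into $\gamma$.

For uniqueness, the integer $n$ is determined by the image of a skyscraper sheaf outside $Z_0$. The groups $\operatorname{Aut}(X)$ and $\operatorname{Pic}^0(X)$ act trivially on $K(\mathcal D_0)=K(\mathbb P^2)$, while $\Gamma_1(3)$ acts faithfully. This determines $\gamma$, and then $f$ and $\mathcal L$.

For $t=x_1x_2x_3$, Lemma 4.3 gives $\operatorname{Pic}^0(X)=0$ and $\operatorname{Aut}(X)=S_3\ltimes(\mathbb C^*)^3$. These automorphisms are induced by elements of $\mathrm{GL}_3$, so they commute with $\alpha$ and $\beta$. The product is therefore direct. ∎

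## 6. Stability conditions

### 6.1. Comparison of the entire stability manifolds

We return to the general setting of Section 3, and identify the Grothendieck groups of $\mathcal D_0$ and $\widetilde{\mathcal D}_0$ by $i_*$. A stability condition $\sigma=(Z,\mathcal P)$ on $\widetilde{\mathcal D}_0$ induces one on $\mathcal D_0$:
$$\theta(\sigma)=\bigl(Z,\ \phi\mapsto\{E\mid i_*E\in\mathcal P(\phi)\}\bigr).$$
This is [Po, Corollary 2.2.2], applied as in [Ar, Lemma 5.1]. The only property of $X$ it uses is that $X$ is a principal divisor.

**Theorem 6.1.** *The map $\theta\colon\operatorname{Stab}(\widetilde{\mathcal D}_0)\to\operatorname{Stab}(\mathcal D_0)$ is an isomorphism of complex manifolds.*

*Proof.* The map does not increase distances and preserves central charges. So it is a local isomorphism.

If $F$ is $\sigma$-stable, then $t$ acts on $F$ by zero, and $i_*i^*F\cong F\oplus F[1]$. Hence $F$ is the push-forward of an HN factor of $i^*F$. It follows that $\theta(\sigma)$ determines $\sigma$.

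For surjectivity, let $(Z,\mathcal P')$ be a stability condition on $\mathcal D_0$. Define $\mathcal P(\phi)$ to be the extension closure of $i_*\mathcal P'(\phi)$. Let $E$ and $F$ be semistable with $\phi(E)<\phi(F)$. The triangle $F[1]\to i^*i_*F\to F$ gives
$$\operatorname{Hom}(i_*F,i_*E)=0,\qquad \operatorname{Ext}^1(i_*F,i_*E)=\operatorname{Ext}^1(F,E).\tag{6.1}$$
The support property is inherited from $\mathcal P'$. So it remains to construct HN filtrations.

Every object of $\widetilde{\mathcal D}_0$ has a filtration with factors $i_*E_1,\dots,i_*E_n$, where each $E_j$ is semistable, of phase $\phi_j$ say. Fix one such filtration. Consider all such filtrations whose total mass is no larger and whose phases lie in the same closed interval. Only finitely many sequences of classes and phases occur among them. Choose one of minimal total mass and, subject to this, with $(\phi_1,\phi_2,\dots)$ lexicographically maximal.

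Suppose that $\phi_j<\phi_{j+1}$. By (6.1), these two factors combine into $i_*N$ for some triangle $E_j\to N\to E_{j+1}$. Replace them by the HN factors of $N$, whose phases lie in $[\phi_j,\phi_{j+1}]$. Minimality gives $m(N)=m(E_j)+m(E_{j+1})$. Maximality then forces $N$ to be semistable of phase $\phi_j$.

The central charges of $E_j$ and $E_{j+1}$ must therefore be positively proportional, so $\phi_{j+1}\ge\phi_j+2$. But then the triangle splits, and $N$ is not semistable. This is a contradiction.

Hence the phases are non-increasing, and grouping equal phases gives an HN filtration. The resulting stability condition maps to $(Z,\mathcal P')$, since an inclusion of slicings is an equality. ∎

### 6.2. Stable objects in the class of a point

We return to Example 3.2. Fix a component of $\operatorname{Stab}(\widetilde{\mathcal D}_0)$. The class $[\mathcal O_x]$ is primitive, and its walls are locally finite. So this component contains a stability condition $\tau$, with central charge defined over $\mathbb Q(\sqrt{-1})$, for which all semistable objects of class $[\mathcal O_x]$ are stable.

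The next lemma is Polishchuk's argument from [Po, §3.5].

**Lemma 6.2.** *The group $G=\mathrm{GL}_3$ fixes $\tau$.*

*Proof.* The hearts $\mathcal P((\phi,\phi+1])$ are noetherian for a dense set of $\phi$. Membership in a noetherian heart is an open condition in families over a smooth base. This is the open heart property of [AP, Po]; see [BCZ, §4] for categories with supports.

Apply it to the $G$-orbits of the HN factors of an object $F$. For every $\varepsilon>0$ we find that $|\phi^\pm(g_*F)-\phi^\pm(F)|<\varepsilon$ on a dense Zariski open subset of $G$. Given $g_0\in G$, choose $g$ in the open subset attached to $g_{0*}F$, with $gg_0$ in the one attached to $F$. Then $|\phi^\pm(g_{0*}F)-\phi^\pm(F)|<2\varepsilon$. Let $\varepsilon$ tend to zero. ∎

Fix $x\in Z_0$, and let $L\cong\mathbb A^1$ be the fiber of $\mathfrak X\to\mathbb P^2$ through $x$. In this subsection we take $t$ to be a cubic not vanishing at $x$, so that $t$ is a coordinate on $L$. Stability on $X$ refers to $\theta(\tau)$.

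Call $\mathcal E\in D^b(\widehat\Lambda)$ a *lattice* if $i^*\mathcal E\in\mathcal D_0$ and $\mathcal E[1/t]\cong\widehat{\mathcal O}_L[1/t]$. A lattice admits a map to $\widehat{\mathcal O}_L$ whose cone lies in $\widetilde{\mathcal D}_0$. It is therefore the completion of an object of $D^b(\mathfrak X)$ that agrees with $\mathcal O_L$ away from $Z_0$. It also satisfies $[i^*\mathcal E]=[\mathcal O_x]$.

**Lemma 6.3.** *There is a lattice $\mathcal E$ such that $E=i_*i^*\mathcal E$ is $\tau$-stable. Moreover, $g_*E\cong E$ for every $g\in G$ fixing $x$.*

*Proof.* Start with $\mathcal E_0=\widehat{\mathcal O}_L$. If $E_n=i^*\mathcal E_n$ is semistable, it has the required stability. Otherwise let $A_n\to E_n\to B_n$ be the triangle in which $B_n$ is the HN factor of lowest phase. Let $\mathcal E_{n+1}$ be the fiber of $\mathcal E_n\to i_*B_n$. The octahedral axiom gives a triangle
$$B_n\to E_{n+1}\to A_n,$$
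and the map $E_{n+1}\to E_n$ factors through $A_n$.

Suppose that the process does not stop. Both $m(E_n)$ and $\phi^+(E_n)$ are non-increasing, while $\phi(B_n)$ is non-decreasing. By Section 2.1, $\phi(B_n)$ is eventually constant. The maps $B_n\to B_{n+1}$ are then epimorphisms of semistable objects, because $A_n$ has no nonzero maps to objects of that phase. They are therefore eventually isomorphisms, and so are the maps $A_{n+1}\to A_n$. After renumbering, we may assume this for all $n$.

Put $\mathcal A=\operatorname{holim}\mathcal E_n$ and $\mathcal B=\operatorname{Cone}(\mathcal A\to\mathcal E_0)$. These complexes are derived $t$-complete, with $i^*\mathcal A=A_0$ and $i^*\mathcal B=B_0$. By derived Nakayama they lie in $D^b(\widehat\Lambda)$. Since $\operatorname{Ext}^{\le0}(A_0,B_0)=0$, we also have $\operatorname{Ext}^{\le0}(\mathcal A,\mathcal B)=0$.

After inverting $t$, both complexes have finite length cohomology over $\widehat R[1/t]$. At any common point of their supports, the Ext vanishing forces every cohomological degree of $\mathcal A$ to be smaller than every cohomological degree of $\mathcal B$. So their total lengths add up to that of $\mathcal E_0[1/t]$, which is one. If $\mathcal B[1/t]$ were zero, then $[B_0]=0$, which is impossible for a semistable object. Thus $\mathcal B$ is a lattice with semistable reduction. By the choice of $\tau$, this proves the first assertion.

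Now let $\mathcal E$ be a lattice with stable reduction. Since $\operatorname{Ext}^{-1}(i^*\mathcal E,i^*\mathcal E)=0$, the ring $\operatorname{End}(\mathcal E)$ has no $t$-torsion. Hence functions vanishing on $L$ act on $\mathcal E$ by zero. If $g$ fixes $x$, then $t$ and its $g$-translate are proportional on $L$. It follows that $g_*\mathcal E$ is a lattice with $i_*i^*g_*\mathcal E\cong g_*E$. By Lemma 6.2, this object is stable of the same phase as $E$.

Finally, $\operatorname{Hom}(\mathcal E,g_*\mathcal E)$ is a nonzero finitely generated $\widehat R$-module. Its reduction modulo $t$ is nonzero and embeds in $\operatorname{Hom}(i^*\mathcal E,i^*g_*\mathcal E)$. So the two stable objects are isomorphic. ∎

For $y=gx\in Z_0$, put $E_y=g_*E$. For $y\notin Z_0$, put $E_y=\mathcal O_y$.

**Proposition 6.4.** *There is an autoequivalence $\Phi$ of $D^b(\mathfrak X)$ with $\Phi(\mathcal O_y)\cong E_y$ for all $y$.*

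*Proof.* Using the function $t$, regard $\mathcal E$ as a family over $L$. Let $U\cong\mathbb G_a^2$ be a subgroup of $G$ acting simply transitively on an affine chart of $\mathbb P^2$ containing $x$. The open immersions $U\times L\to\mathfrak X$, $(u,l)\mapsto gul$, cover $\mathfrak X$ as $g$ varies. Translating $\mathcal E$ gives a family with fibers $E_y$ on each of these charts.

The fibers have scalar endomorphisms and no negative self-extensions. By cohomology and base change, the families are locally isomorphic on overlaps, uniquely up to units. Since $H^2_{\mathrm{Zar}}(\mathfrak X,\mathcal O^*)=0$, they glue [BBD, Théorème 3.2.4]. The resulting kernel is supported on $\mathfrak X\times_R\mathfrak X$. Away from $Z_0$, it is a line bundle on the diagonal. Let $\Phi$ be the associated functor.

As $\omega_{\mathfrak X}$ is trivial, the left and right adjoints of $\Phi$ have isomorphic kernels. Denote this common adjoint by $\Phi'$. The composite $\operatorname{id}\to\Phi'\Phi\to\operatorname{id}$ of a unit and a counit is an element of $R$. It is invertible away from $\mathfrak m$, hence invertible. So for $y\in Z_0$ we can write
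$$\Phi'\Phi(\mathcal O_y)\cong\mathcal O_y\oplus C_y,$$
with $C_y$ supported on $Z_0$.

By stability and Serre duality, $\operatorname{Ext}^k(C_y,\mathcal O_z)$ vanishes for $k\notin[0,3]$. For $k=0$ and $k=3$, it is nonzero exactly when $z\ne y$ and $E_z\cong E_y$. The set of such $z$ is the support of $H^0(C_y)$, so it is closed. It is also invariant under the stabilizer of $y$, which is transitive on $Z_0\setminus\{y\}$. Hence it is empty.

Thus $C_y$ is locally a two-term complex of vector bundles that is generically exact. So it is a shifted sheaf. The numbers $\chi(\mathcal O(-k),\Phi'\Phi(\mathcal O_y))$ do not depend on $y\in\mathfrak X$, and they equal $1$ for $y\notin Z_0$. Hence $C_y$ has zero Hilbert polynomial, and $C_y=0$.

It follows that $\Phi$ is fully faithful. Since its two adjoints agree, its image is a direct factor of the indecomposable category $D^b(\mathfrak X)$. So $\Phi$ is an equivalence. ∎

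### 6.3. Proof of Theorem 1.1

Let $\Phi$ be as in Proposition 6.4. Apply Proposition 4.1 to the completion of the tilting complex $\Phi(\mathcal T)$. We obtain $\Psi\in B(\mathfrak X)$ that carries the skyscraper sheaves on $Z_0$ onto the objects $E_y$ with $y\in Z_0$. Hence $\Psi^{-1}(\tau)$ is geometric.

By [BM], the geometric stability conditions lie in a single component $\operatorname{Stab}^\dagger(\widetilde{\mathcal D}_0)$, which is preserved by $[1]$, $\alpha$ and $\beta$. Proposition 5.3 now shows that $\tau$ lies in this component. The component containing $\tau$ was arbitrary, so $\operatorname{Stab}(\widetilde{\mathcal D}_0)=\operatorname{Stab}^\dagger(\widetilde{\mathcal D}_0)$. This space is simply connected by [BM, Theorem 7.1].

Theorem 6.1 transfers both properties to $\operatorname{Stab}(\mathcal D_0)$, for every $t$. ∎
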